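\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,mathtools,parskip,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\diag{diag}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[Non-uniqueness of entropy solutions in one dimension]{An inverse cascade and non-uniqueness of entropy solutions in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that entropy solutions of strictly hyperbolic systems of conservation laws in one space dimension need not be unique. This happens for systems with a strictly convex entropy whose fields are all genuinely nonlinear or linearly degenerate, among them Maxwell's equations in a Kerr medium and a $3\times3$ system with rational flux. The solutions are small, H\"older continuous with every exponent below one, and conserve every entropy. The Lipschitz hypothesis in the weak--strong uniqueness theorem of Dafermos and DiPerna is therefore sharp in the H\"older scale. The proof adapts the inverse cascade and shooting argument of Cheskidov, Dai and Palasek for the Obukhov dyadic model. A pulse enters from infinite frequency, seeds each larger scale through its square, and is amplified there by a wave train stored in the initial datum.
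\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider the Cauchy problem for a system of $m+1$ conservation laws on the line,
\begin{equation}\label{CL}
u_t+F(u)_x=0,\qquad u(\cdot,0)=\bar u .
\end{equation}
The flux $F$ is smooth near a state $u_*\in\R^{m+1}$, and $DF$ has simple real eigenvalues $\lambda_0,\dots,\lambda_m$ with right eigenvectors $r_0,\dots,r_m$. The $j$th field is \emph{genuinely nonlinear} if $\nabla\lambda_j\cdot r_j\neq0$ and \emph{linearly degenerate} if $\nabla\lambda_j\cdot r_j\equiv0$. An \emph{entropy pair} consists of $C^1$ functions $\eta,q$ with $\nabla q=\nabla\eta\,DF$. When $\eta$ is strictly convex, a bounded weak solution with $\eta(u)_t+q(u)_x\leq0$ is called an \emph{entropy solution}. If each field is of one of the two types above, uniqueness is known in two situations:
\begin{itemize}
\item a Lipschitz solution is the only entropy solution with its datum \cite{Daf,DiP};
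\item entropy solutions of small total variation exist \cite{Gli} and are unique in that class \cite{BLY,BG,BDL}; see \cite{CKV} for a larger class when there are two equations.
\end{itemize}
Whether entropy solutions that are merely small in $L^\infty$ are unique is a long-standing question, for which we refer to the survey \cite{Bre}. In two or more dimensions, convex integration gives a negative answer \cite{DLS,CDK}. In one dimension, Chen, Vasseur and Yu \cite{CVY} used convex integration to produce non-unique continuous weak solutions of certain $2\times2$ systems, but without an entropy inequality. Obstructions to adding one are studied in \cite{KS}. It has also been known since Joly, M\'etivier and Rauch \cite{JMR} that resonances in $3\times3$ systems can magnify the total variation of a small solution by an arbitrarily large factor. We are not aware of an earlier example of two small entropy solutions with the same datum for a system of the above type.

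The purpose of this paper is to construct such examples, for a class of systems described by conditions on their quadratic interaction coefficients.

\subsection{Non-uniqueness of entropy solutions}

Let $r_0^*,\dots,r_m^*$ be the basis dual to $r_0,\dots,r_m$. For distinct $j,k\in\{1,\dots,m\}$ define, at the state $u_*$,
\[
b_{jk}=r_j^*\cdot D^2F(r_0,r_k),\qquad
\Gamma_{jk}=-\frac{b_{jk}b_{kj}}{(\lambda_j-\lambda_k)^2},\qquad
c_j=\frac1{\lambda_j-\lambda_0}.
\]
We call the pair $\{j,k\}$ \emph{coupled} if $(b_{jk},b_{kj})\neq(0,0)$. The fields $1,\dots,m$ may be numbered in any order. Our hypotheses are the following.
\begin{itemize}
\item[(H1)] The field $0$ is linearly degenerate, and $\lambda_0<\lambda_j$ for all $j\geq1$.
\item[(H2)] The field $1$ is genuinely nonlinear, $\Gamma_{12}>0$, and $\Gamma_{12}>\Gamma_{jk}$ for every other pair.
\item[(H3)] Different coupled pairs have different values of $|c_j-c_k|$.
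\end{itemize}
For three equations, (H3) is empty and the condition on $\Gamma$ is just $b_{12}b_{21}<0$.

\begin{theorem}[Non-uniqueness]\label{th:main}
Assume \textup{(H1)--(H3)}, and let $T,\delta>0$ and $\alpha_0\in(0,1)$. There is a datum $\bar u$, equal to $u_*$ outside a compact set, for which \eqref{CL} has uncountably many weak solutions on $\R\times[0,T]$ with the following properties.
\begin{itemize}
\item[(i)] $u\in C^\alpha(\R\times[0,T])$ for every $\alpha<1$, and $\|u-u_*\|_{C^{\alpha_0}}\leq\delta$.
\item[(ii)] $u$ is locally Lipschitz away from the line $x=\lambda_0(u_*)t$.
\item[(iii)] $\eta(u)_t+q(u)_x=0$ in the sense of distributions for every entropy pair.
\end{itemize}
One of them is the traveling wave $\bar u(x-\lambda_0(u_*)t)$. Each of the others differs from it at arbitrarily small times.
\end{theorem}

The theorem does not require an entropy to exist, but it applies to physical systems that have one. Let $p,v\in\R^2$ and consider
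\begin{equation}\label{string}
p_t=v_x,\qquad v_t=\Big(\Sigma(|p|)\frac p{|p|}\Big)_x .
\end{equation}
These are the equations of a planar elastic string with tension $\Sigma$. They are also Maxwell's equations for plane waves in an isotropic dielectric: $p$ is the electric displacement, $\Sigma(|p|)p/|p|$ is the electric field, and $v$ is the magnetic field rotated by a right angle. In a Kerr medium, $\Sigma$ is the inverse function of $s\mapsto s+s^3$.

\begin{corollary}[Elastic strings and Kerr media]\label{cor:string}
Let $u_*=(p_*,v_*)$ with $\rho=|p_*|>0$, and suppose that
\[
0<\Sigma'(\rho)<\Sigma(\rho)/\rho,\qquad \Sigma''(\rho)\neq0 .
\]
Near $u_*$ the system \eqref{string} is strictly hyperbolic, every field is genuinely nonlinear or linearly degenerate, and the energy is a strictly convex entropy. The conclusion of Theorem~\ref{th:main} holds. For a Kerr medium this applies at every state with $p_*\neq0$.
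\end{corollary}

Three equations already suffice.

\begin{corollary}[A $3\times3$ system]\label{cor:three}
There is a rational flux near $0\in\R^3$ with a strictly convex entropy, one linearly degenerate field and two genuinely nonlinear fields, for which the conclusion of Theorem~\ref{th:main} holds.
\end{corollary}

\begin{remark}
By \cite{Daf,DiP}, the exponent $\alpha=1$ cannot be reached in these corollaries. The solutions also have finite $p$-variation in $x$ for every $p>1$, so the uniqueness theory for small total variation does not extend to any of these classes. Since the solutions are continuous, no admissibility condition on shocks can distinguish them.
\end{remark}

\begin{remark}
The method needs at least three equations and a linearly degenerate field of extreme speed. It says nothing about $2\times2$ systems, or about gas dynamics, where the degenerate field is the middle one.
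\end{remark}

\subsection{The cascade mechanism}

Our starting point is the work of Cheskidov, Dai and Palasek \cite{CDP26} on the Obukhov model
\[
X_k'=-\nu N_k^2X_k+N_k^\alpha X_{k+1}^2-N_{k-1}^\alpha X_{k-1}X_k ,
\]
which elucidates their construction \cite{CDP25} for the Navier--Stokes equations. The term $X_{k+1}^2$ lets each shell excite the one below it. They place energy on a remote shell and choose its amplitude by shooting, so that a pulse of controlled size visits every lower shell. A Lyapunov function with a cross term gives bounds that do not depend on the starting shell, and in the limit a nonzero solution emerges from zero data. We follow this scheme.

For \eqref{CL} with a convex entropy, weak--strong uniqueness forbids a cascade from constant data, so its energy must be stored in $\bar u$. Our datum is a sequence of wave trains of the field $0$, with frequencies $N_n\to\infty$, accumulating at the origin. In a suitable frame they form a stationary solution. A pulse made of the other fields moves away from the origin and meets the trains one after another. Each step has two stages.

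First, the pulse that leaves train $n+1$ steepens slightly, because the field $1$ is genuinely nonlinear. This creates a component at the much lower frequency $N_n$, of a definite sign and proportional to the \emph{energy} of the pulse. Second, train $n$ amplifies this seed exponentially by parametric resonance between the fields $1$ and $2$, and it does not amplify the old pulse. For suitably normalized amplitudes the result is
\[
X_n\approx X_{n+1}^2 .
\]

Several ingredients come from earlier work. A quadratic seed followed by exponential growth appears in the forward cascade of \cite[Section 1.2]{CDP26}. Amplifiers stored in the datum were used by Palasek \cite{Pal} for a dyadic model. Hou, Qin, Song and Zhang \cite{HQSZ} combined such amplifiers with a quadratic transfer between scales to obtain non-unique Leray--Hopf solutions. Resonant triads in conservation laws go back to Majda and Rosales \cite{MR}, and the instability that we use is analogous to the decay of Alfv\'en waves \cite{GO}. Our linearized equation is of the type studied by Colombini, De Giorgi and Spagnolo \cite{CDS}; see also \cite{CJS} for linear non-uniqueness. What is specific to the present problem is that we evolve in the label of the $0$-characteristics instead of in time. The wave trains are then met one at a time, and no shock forms.

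\textbf{Organization of the paper.} Section~\ref{sec:lag} sets up this evolution and its nonlinear estimates. Section~\ref{sec:amp} defines the datum and analyzes one wave train. Section~\ref{sec:cascade} constructs the cascade and proves Theorem~\ref{th:main}, and Section~\ref{sec:ex} proves the corollaries.

\section{Lagrangian coordinates and a Lyapunov function}\label{sec:lag}

After a translation in $u$ and a Galilean change of frame, we may assume that $u_*=0$, $F(0)=0$ and $\lambda_0(0)=0$. Let $U(a,w)$, for $a\in\R$ and $w\in\R^m$, be the point reached at time $a$ by the integral curve of $r_0$ that starts from $\sum_{j\geq1}w_jr_j(0)$. Write $z=(a,J)$ and $z_*=(0,1)$, and set
\[
\mathcal R(z,w)=(JU,\,J),\qquad
\mathcal F(w)=\big(F(U)-\lambda_0(U)U,\,-\lambda_0(U)\big).
\]
By (H1), $\mathcal F$ does not depend on $a$. Also $\mathcal F(0)=0$, and $\mathcal R$ is a diffeomorphism near $(z_*,0)$. If $y$ labels the $0$-characteristics and $J=\partial x/\partial y$, the classical change of variables (cf.\ \cite{Wag}) turns \eqref{CL} into
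\begin{equation}\label{cons}
\partial_t\mathcal R(z,w)+\partial_y\mathcal F(w)=0,
\end{equation}
or equivalently
\begin{equation}\label{noncons}
J_t=\partial_y\lambda_0,\qquad JU_t+(DF-\lambda_0)U_y=0 .
\end{equation}

Let $H(a,w)$ be the matrix of $DF(U)$ acting on $\R^{m+1}/\R r_0(U)$ in the basis $\partial_{w_j}U$, and let $A(z,w)=J(H-\lambda_0)^{-1}$. By \eqref{noncons}, the last $m$ rows of $(D\mathcal R)^{-1}D\mathcal F$ form the matrix $A^{-1}$. Hence there is a smooth $2\times m$ matrix $\beta(z,w)$ with
\begin{equation}\label{beta}
D\mathcal R\,(\beta\xi,\xi)=D\mathcal F\,A\xi\qquad\text{for all }\xi\in\R^m,
\end{equation}
and \eqref{cons} is equivalent to the two differential equations in
\begin{equation}\label{sys}
w_y+A(z,w)w_t=0,\qquad z_t=\beta(z,w)w_t,\qquad z(y,0)=z_0(y):=(a_0(y),1).
\end{equation}
Here $a_0$ is a given small function, which describes the datum $\bar u(x)=U(a_0(x),0)$. We regard $y$ as the evolution variable. For each $y$, the function $z(y,\cdot)$ is determined from $w(y,\cdot)$ by an ordinary differential equation.

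The eigenvalues of $A$ are $c_j(z,w)=J/(\lambda_j-\lambda_0)$. Fix $\underline c>0$ and $\overline c\geq1$ such that they lie in $(\underline c,\overline c)$ near $(z_*,0)$. Choose a smooth matrix $P(z,w)$ with $P(z_*,0)=I$ and
\[
PAP^{-1}=\Lambda:=\diag(c_j(z,w)).
\]
We write $A_0(a)$, $P(a)$, $\Lambda(a)$, $c_j(a)$ for the values at $z=(a,1)$, $w=0$, so that $A_0(0)=\Lambda_*:=\diag(c_j)$. Multiplying the rows of $P$ by functions of $a$, we arrange that
\[
K(a):=P'(a)P(a)^{-1}
\]
has zero diagonal. We abbreviate $K_{jk}=K_{jk}(0)$.

\begin{lemma}\label{l:coeff}
For $j\neq k$, we have $A_0'(0)_{jk}=(c_j-c_k)K_{jk}=-c_j^2b_{jk}$. In particular, $K_{jk}K_{kj}=\Gamma_{jk}$.
\end{lemma}

\begin{proof}
The first equality follows by differentiating $PA_0=\Lambda P$. Let $\mu=r_j^*\cdot Dr_0\,r_k$ at the origin. Differentiating $DFr_0=\lambda_0r_0$ along $r_k$ gives $b_{jk}+\lambda_j\mu=0$. Differentiating the definition of $H$ in $a$, and using $\partial_a\partial_{w_k}U=Dr_0\,r_k$, gives
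\[
\partial_aH_{jk}=b_{jk}+(\lambda_j-\lambda_k)\mu=b_{jk}\lambda_k/\lambda_j .
\]
Since $A_0=H^{-1}$, we obtain $A_0'(0)_{jk}=-c_jc_k\,\partial_aH_{jk}=-c_j^2b_{jk}$.
\end{proof}

From now on $\|\cdot\|$ is the norm of $L^2(\R_t)$, the Fourier transform is $\hat f(\sigma)=\int e^{-i\sigma t}f\,dt$, and
\[
\vartheta(y):=\|w_{tt}(y)\| .
\]
Every $w(y,\cdot)$ will be supported in $[0,1]$, so that $|w|+|w_t|\leq2\vartheta$. For small $\vartheta$, the second equation in \eqref{sys} gives $|z-z_0|+|z_t|+\|z_{tt}\|\leq C\vartheta$. The function
\[
\zeta:=z-z_0-\beta(z_0,0)w=\int_0^t\big(\beta(z,w)-\beta(z_0,0)\big)w_t\,dt'
\]
satisfies $|\zeta|\leq C\vartheta(\|z-z_0\|_{L^2(0,1)}+\|w\|)$. It follows that
\begin{equation}\label{zL2}
\|z-z_0\|_{L^2(0,1)}\leq C\|w\|,\qquad|\zeta|\leq C\vartheta\|w\|,\qquad
\|(A-A_0(a_0))w_t\|\leq C\vartheta\|w\| .
\end{equation}
Differentiating the equation for $z$ in $y$, and using $|w_y|+\|w_{yt}\|\leq C\vartheta$ with Gr\"onwall's inequality, we also get
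\begin{equation}\label{zy}
|z_y-z_0'|\leq C(1+|a_0'|)\vartheta .
\end{equation}

\begin{lemma}\label{l:lwp}
There is $\vartheta_0>0$ with the following property. Let $0<y_0<y_1\leq1/\overline c$, and let $a_0$ be continuous and piecewise smooth on $[y_0,y_1]$ with $|a_0|\leq\vartheta_0$. Let $w(y_0)$ be smooth and supported in $[\underline cy_0,\overline cy_0]$, with $\vartheta(y_0)<\vartheta_0$. Then \eqref{sys} has a unique solution, smooth in $t$ and piecewise smooth in $y$, which exists up to $y_1$ or until $\vartheta$ reaches $\vartheta_0$. It satisfies
\begin{equation}\label{cone}
\supp w(y,\cdot)\subset[\underline cy,\overline cy].
\end{equation}
Solutions with $\vartheta\leq\vartheta_0$ depend continuously on $w(y_0)$ in $H^1$.
\end{lemma}

\begin{proof}
We use the usual iteration for quasilinear hyperbolic systems \cite[Chapter 2]{Maj}. Let $\tilde w$ be supported in $0\leq t\leq1$ and small in $L^\infty_yH^2_t$, with $\tilde w_y\in L_y^\infty H^1_t$. Define $\tilde z$ by the second equation of \eqref{sys}. Then $\|\tilde z_t\|_{H^{s-1}}\leq C_s\|\tilde w\|_{H^s}$ for $s\geq1$, and $\tilde z_y$ is bounded as in \eqref{zy}. For two such functions, Gr\"onwall's inequality gives
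\[
\|\tilde z^1-\tilde z^2\|_{L^\infty}+\|\tilde z^1_t-\tilde z^2_t\|\leq C\|\tilde w^1-\tilde w^2\|_{H^1}.
\]
Thus the linear system $w_y+A(\tilde z,\tilde w)w_t=0$ has the Lipschitz symmetrizer $P^TP$, and its coefficients obey the same estimates as if they were local functions of $\tilde w$. On a short interval, whose length depends only on $\|a_0'\|_\infty$, the map $\tilde w\mapsto w$ preserves a small $H^2$ bound and is a contraction in $H^1$. The tame $H^s$ estimates propagate smoothness, and the $H^1$ difference estimate gives uniqueness and continuous dependence. Finally, \eqref{cone} follows from finite speed of propagation.
\end{proof}

A direct energy estimate for $\vartheta$ would lose a factor $\exp(C\int|a_0'|)$, which is far too large for our purposes. We remove this loss by adding a cross term to the energy, in the manner of a normal form.

\begin{lemma}\label{l:lyap}
Let $N$ be sufficiently large. Suppose that on an interval $[y_0,y_1]$ as in Lemma~\ref{l:lwp} the function $a_0$ is smooth, $|a_0'|\leq N$, $|a_0''|\leq N^2$, and $\vartheta\leq N^{-5}$. Then
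\[
\sup_{[y_0,y_1]}\vartheta\leq C\vartheta(y_0)+CN^4\sup_{[y_0,y_1]}\|w\|,
\]
where $C$ does not depend on $N$.
\end{lemma}

\begin{proof}
Let $\phi=P(z,w)w_t$ and $\psi=P(z,w)w_{tt}$. The commutators that arise on differentiating the equation for $w$ once or twice in $t$ are $O(\vartheta^2)$ in $L^2$. By \eqref{zy}, we have $P_yP^{-1}=a_0'K(a_0)+O(N\vartheta)$, while $P_t$, $\Lambda_t$ and $\Lambda-\Lambda(a_0)$ are $O(\vartheta)$. Therefore both $\phi$ and $\psi$ solve
\[
f_y+\Lambda f_t=a_0'K(a_0)f+O_{L^2}(N\vartheta^2),
\]
and $\phi_t=\psi+O_{L^2}(\vartheta^2)$. Integration by parts gives
\begin{align*}
\frac d{dy}\frac12\|\psi\|^2&=a_0'\sum_{j\neq k}K_{jk}(a_0)\int\psi_j\psi_k\,dt+O(N\vartheta^3),\\
\frac d{dy}\int\psi_j\phi_k\,dt&=\big(c_j(a_0)-c_k(a_0)\big)\int\psi_j\psi_k\,dt+O(N\vartheta\|w_t\|+N\vartheta^3).
\end{align*}
Define
\[
\mathcal H=\frac12\|\psi\|^2-\sum_{j\neq k}\frac{a_0'K_{jk}(a_0)}{c_j(a_0)-c_k(a_0)}\int\psi_j\phi_k\,dt .
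\]
The leading terms cancel in $\mathcal H'$, and so
\[
|\mathcal H'|\leq CN^2(\vartheta\|w_t\|+\vartheta^3),\qquad
\big|\mathcal H-\tfrac12\|\psi\|^2\big|\leq CN\vartheta\|w_t\| .
\]
Put $Y=\sup\vartheta$ and $Z=\sup\|w\|$. Since $\|w_t\|^2\leq\vartheta\|w\|$ and $\|\psi\|\approx\vartheta$, integration yields
\[
Y^2\leq C\vartheta(y_0)^2+CN^2Y^{3/2}Z^{1/2}+CN^2Y^3 .
\]
The last term is absorbed because $Y\leq N^{-5}$. Young's inequality finishes the proof.
\end{proof}

The next lemma uses the conservation form. It shows that the force exerted on a given frequency is controlled by the energy $\|w\|^2$, however rapidly $w$ oscillates.

\begin{lemma}\label{l:source}
There is a smooth function $W=W(a_0,w)=w+O(|w|^2)$ such that solutions of \eqref{sys} satisfy
\begin{equation}\label{Weq}
\partial_y\widehat W+i\sigma A_0(a_0)\widehat W=h,\qquad
|h(y,\sigma)|\leq C(1+|\sigma|+|a_0'|)\|w(y)\|^2 .
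\end{equation}
There is also a quadratic map $Q:\R^m\to\R^m$ such that, on intervals where $a_0=0$,
\begin{equation}\label{hfree}
h=-i\sigma\widehat{Q(w)}+O\big((1+|\sigma|)\vartheta\|w\|^2\big).
\end{equation}
Its diagonal coefficients are $q_j:=Q_j(e_j)=-\frac12c_j^2\,\nabla\lambda_j\cdot r_j(0)$.
\end{lemma}

\begin{proof}
Let $\Pi(a)$ be $A_0(a)$ times the last $m$ rows of $D\mathcal R((a,1),0)^{-1}$. Then $\Pi(a)D\mathcal F(0)=I$ for all $a$. Set
\[
W=\Pi(a_0)\mathcal F(w),\qquad
\mathcal Q=\Pi(a_0)\big(\mathcal R(z,w)-\mathcal R(z_0,0)\big)-A_0(a_0)W .
\]
We have $W=w+O(|w|^2)$ and $\Pi'(a_0)\mathcal F(w)=O(|w|^2)$, and $\mathcal Q$ vanishes to second order in $(z-z_0,w)$. By \eqref{cons},
\[
W_y+A_0(a_0)W_t=-\mathcal Q_t+a_0'\,\Pi'(a_0)\mathcal F(w).
\]
The function $\mathcal Q_t$ is supported in $[0,1]$, and
\[
\widehat{\mathcal Q_t}=e^{-i\sigma}\mathcal Q|_{t=1}+i\sigma\int_0^1e^{-i\sigma t}\mathcal Q\,dt,\qquad
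\big|\mathcal Q|_{t=1}\big|\leq C\sup|\zeta|^2 .
\]
So \eqref{Weq} follows from \eqref{zL2}. When $a_0=0$, let $Q(w)$ be the quadratic part of $\mathcal Q$ evaluated at $z-z_*=\beta(z_*,0)w$. Then $|\mathcal Q-Q(w)|\leq C(|w|^3+|\zeta||w|+|\zeta|^2)$, and \eqref{zL2} gives \eqref{hfree}.

To compute $q_j$, take a curve $(z,w)(s)$ through $(z_*,0)$ such that $\dot w$ is a $j$th eigenvector of $A$, $\dot w(0)=e_j$, and $\dot z=\beta\dot w$. Let $c(s)=J/(\lambda_j-\lambda_0)$ along the curve. By \eqref{beta}, $\dot{\mathcal R}=c\,\dot{\mathcal F}$. This says that $\dot J=-c\dot\lambda_0$ and that $\dot U$ is a $j$th eigenvector of $DF$, necessarily with $\dot U(0)=r_j$. Hence
\[
\dot c(0)=-c_j^2\dot\lambda_0-c_j^2(\dot\lambda_j-\dot\lambda_0)=-c_j^2\,\nabla\lambda_j\cdot r_j .
\]
Applying $\Pi(0)$ to $\dot{\mathcal R}=c\,\dot{\mathcal F}$ gives $\Lambda_*\dot W+\dot{\mathcal Q}=c\dot W$. The terms of order $s$ in the $j$th component of this identity read $2q_j=\dot c(0)$.
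\end{proof}

We now fix the normalization of the eigenvectors. Choose the signs of $r_1,r_2$ so that $q_1>0$ and $q_2\geq0$. Choose the length of $r_2$ so that $|K_{12}|=|K_{21}|$. By (H2) and Lemma~\ref{l:coeff} these two numbers have the same sign, and both change sign with $r_0$. We may therefore assume that
\begin{equation}\label{normal}
q_1>0,\qquad q_2\geq0,\qquad K_{12}=K_{21}=:2\gamma>0 .
\end{equation}

\section{The amplifiers}\label{sec:amp}

\subsection{The initial datum}

Let
\[
N_n=2^{n!},\qquad \ell_n=N_{n-1}^{-3}.
\]
Let $y_n^-$ and $y_n^+$ be points of $(\pi/N_n)\mathbb Z$ nearest to $\ell_n$ and $(1+\frac1n)\ell_n$, and put $d_n=y_n^+-y_n^-$. Define the gain $G_n$ and the amplitude $\eps_n$ by
\begin{equation}\label{gain}
e^{G_n}N_n\ell_n^{1/2}N_{n+1}^{-20}=N_n^{-10},\qquad\gamma\eps_nN_nd_n=G_n .
\end{equation}
For a large integer $n_0$, set
\begin{equation}\label{datum}
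a_0(y)=\sum_{n\geq n_0}\eps_n\sin(N_ny)\,\mathbf 1_{[y_n^-,y_n^+]}(y).
\end{equation}
Below, $o(1)$ refers to $n\to\infty$, and the constants $c,C>0$ depend only on the system. The sequence $G_n$ is increasing and comparable to $(n+1)!$. We will use repeatedly that
\begin{equation}\label{sizes}
\begin{gathered}
N_{n+1}=N_n^{n+1},\qquad \ell_n=N_n^{-3/n},\qquad d_n\approx\ell_n/n,\\
G_{n+1}=N_{n-1}^{o(1)},\qquad e^{G_n}\geq N_n^n,\qquad\eps_n=N_n^{-1+o(1)} .
\end{gathered}
\end{equation}
The terms of \eqref{datum} are continuous and have disjoint supports, so
\begin{equation}\label{holder}
\|a_0\|_{C^\alpha}\leq C\sup_{n\geq n_0}\eps_nN_n^\alpha .
\end{equation}
For each $\alpha<1$, this is finite and tends to zero as $n_0\to\infty$.

\subsection{The two-wave mechanism}

Fix $n$ and drop it from the notation. For $y^-\leq y'\leq y\leq y^+$, let $\mathcal T_\sigma(y,y')$ be the solution operator of $f'+i\sigma A_0(a_0(y))f=0$. Define
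\[
B=\frac Gd,\qquad g(y)=B(y-y^-),\qquad\sigma_*=\frac N{c_1-c_2},\qquad
\mathcal B=\big\{\sigma:\big||\sigma(c_1-c_2)|-N\big|\leq4B\big\}.
\]
The resonant band $\mathcal B$ has measure at most $CB$, and $|\sigma|\approx N$ on it.

\begin{lemma}\label{l:amp}
There is $\theta\in(0,1)$ such that the following hold for all large $n$.
\begin{itemize}
\item[(i)] $|\mathcal T_\sigma(y,y')|\leq Ce^{g(y)-g(y')}$ for $\sigma\in\mathcal B$, and $|\mathcal T_\sigma(y,y')|\leq Ce^{\theta(g(y)-g(y'))}$ for $\sigma\notin\mathcal B$. If $|\sigma|\geq N^2$, then $|\mathcal T_\sigma(y,y')|\leq C$.
\item[(ii)] For $f\in\mathbb C^m$,
\[
e^{i\sigma_*c_1y^+}\big(\mathcal T_{\sigma_*}(y^+,y^-)f\big)_1
=\tfrac12e^G\big(e^{i\sigma_*c_1y^-}f_1+e^{i\sigma_*c_2y^-}f_2\big)+o(1)e^G|f| .
\]
\item[(iii)] If $\sigma\in\mathcal B$ and $f'+i\sigma A_0(a_0)f=h$ on $[y^-,y^+]$, then
\[
\big|2|f_1(y^+)|^2-|f(y^+)|^2\big|\leq C|f(y^-)|^2+C\eps^{1/2}G\sup|f|^2+C\sup|f|\int_{y^-}^{y^+}|h|\,dy .
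\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $s=Ny$ and $\tau=\sigma/N$, and denote $d/ds$ by a dot. The equation becomes $\dot f=-i\tau A_0(a)f$ with $a=\eps\sin s$, on an interval of length $G/(\gamma\eps)$. Note that $\dot g=\gamma\eps$.

\smallskip
\noindent\emph{High frequencies.}
The vector $v=P(a)f$ solves $\dot v=-i\tau\Lambda(a)v+\dot aK(a)v$. For $|\tau|\geq1$, define a matrix $\Xi$ with zero diagonal by
\[
\Xi_{jk}=\frac{\dot aK_{jk}(a)}{i\tau(c_j(a)-c_k(a))}.
\]
Then $i\tau[\Lambda,\Xi]=\dot aK$ and $|\Xi|+|\dot\Xi|\leq C\eps/|\tau|$. Hence $\tilde v=(I-\Xi)v$ solves $\dot{\tilde v}=-i\tau\Lambda\tilde v+O(\eps/|\tau|)\tilde v$, and
\[
|\mathcal T_\sigma(y,y')|\leq C\exp\big(C(g(y)-g(y'))/|\tau|\big).
\]
This proves (i), for any $\theta\geq\frac12$, when $|\tau|$ exceeds a sufficiently large constant $\tau_0$.

\smallskip
\noindent\emph{Bounded frequencies.}
Let $|\tau|\leq\tau_0$ and $v=e^{i\tau\Lambda_*s}f$. Then $\dot v=\eps\mathsf M(s)v+O(\eps^2)v$, where
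\[
\mathsf M_{jk}(s)=\frac\tau2A_0'(0)_{jk}\Big(e^{i(\tau(c_j-c_k)-1)s}-e^{i(\tau(c_j-c_k)+1)s}\Big).
\]
Write $\mathsf M=\mathsf M_{\rm res}+\dot\Xi$, where $\mathsf M_{\rm res}$ collects the exponentials whose frequency is at most $\eps^{1/2}$ in absolute value, and now $|\Xi|\leq C\eps^{-1/2}$. The vector $\xi=(I-\eps\Xi)v=v+O(\eps^{1/2})v$ solves
\begin{equation}\label{avg}
\dot\xi=\eps\mathsf M_{\rm res}\xi+O(\eps^{3/2})\xi .
\end{equation}
The coefficient of the error has integral $O(\eps^{1/2}G)=o(1)$ over the whole interval. By Gr\"onwall's inequality, a bound $Ce^{\kappa(s-s')}$ for the solution operator without the error gives the same bound with it. Moreover, the two operators then differ by $o(1)e^{\kappa(s-s')}$.

By (H3) and Lemma~\ref{l:coeff}, either $\mathsf M_{\rm res}=0$, in which case we may take $\kappa=0$, or there is exactly one ordered coupled pair $(j,k)$ for which $\Delta=\tau(c_j-c_k)-1$ satisfies $|\Delta|\leq\eps^{1/2}$. In the second case we replace the prefactor $\tau$ by $1/(c_j-c_k)$, which only adds to the error in \eqref{avg}. The system without error is then
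\begin{equation}\label{two}
\dot\xi_j=\frac\eps2K_{jk}e^{i\Delta s}\xi_k,\qquad
\dot\xi_k=\frac\eps2K_{kj}e^{-i\Delta s}\xi_j,
\end{equation}
and the other components are constant.

Suppose that $\{j,k\}\neq\{1,2\}$. If $\Gamma_{jk}\neq0$, rescale $\xi_k$ so that the two coefficients have equal modulus. The Hermitian part of the matrix in \eqref{two} then has norm $\frac\eps2\max(\Gamma_{jk},0)^{1/2}$. If $\Gamma_{jk}=0$, one coefficient vanishes and a rescaling makes the other as small as we wish. Since $\Gamma_{jk}<\Gamma_{12}=4\gamma^2$, we may take $\kappa=\theta\gamma\eps$ with a fixed $\theta\in[\frac12,1)$.

Suppose that $\{j,k\}=\{1,2\}$. By \eqref{normal} we may take $\kappa=\gamma\eps$. In the variables $e^{-i\Delta s/2}\xi_j$ and $e^{i\Delta s/2}\xi_k$, the system has a constant matrix whose square is $(\gamma^2\eps^2-\Delta^2/4)I$. If $\sigma\notin\mathcal B$, then $|\Delta|>4\gamma\eps$, and the exponential of this matrix is uniformly bounded. This completes the proof of (i).

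At $\sigma=\sigma_*$ we have $\Delta=0$, and the solution of \eqref{two} ends at $\xi_1\cosh G+\xi_2\sinh G$ in its first component. This gives (ii). Finally, for $\sigma\in\mathcal B$ the system \eqref{two} conserves $|\xi_1|^2-|\xi_2|^2$, and hence $2|\xi_1|^2-|\xi|^2$. The source $h$ adds a term $O(|h|/N)$ to \eqref{avg}. Differentiating $2|\xi_1|^2-|\xi|^2$ and integrating in $s$ gives (iii).
\end{proof}

\section{The inverse cascade}\label{sec:cascade}

\subsection{Transfer through one shell}

We call $w(y_n^+,\cdot)$ an \emph{$n$-pulse} if it is smooth, satisfies \eqref{cone}, and
\begin{equation}\label{pulse}
\|w_{tt}\|\leq N_n^{-5},\qquad
\|w\|^2\leq3\|w_1\|^2,\qquad
\sup_{|\sigma|\leq N_{n-1}^2}|\hat w(\sigma)|\leq N_{n-1}^{1/2}\|w\|^2 .
\end{equation}
The second condition puts a fixed share of the energy in the genuinely nonlinear field. The third says that the next shell has not yet been seeded appreciably. The normalized amplitude of the pulse is
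\[
X_n=N_n^{10}\|w(y_n^+)\| .
\]

\begin{proposition}\label{p:transfer}
Let $n_0$ be sufficiently large and $n\geq n_0$. Suppose that $w(y_{n+1}^+)$ is an $(n+1)$-pulse with $G_{n+1}^{-1}\leq X_{n+1}\leq G_{n+1}$. Then the solution of \eqref{sys} exists on $[y_{n+1}^+,y_n^+]$ and satisfies $\vartheta\leq N_n^{-5}$ there. Moreover, $w(y_n^+)$ is an $n$-pulse, and
\begin{equation}\label{obukhov}
cX_{n+1}^2\leq X_n\leq C(nG_n)^{1/2}X_{n+1}^2 .
\end{equation}
\end{proposition}

\begin{proof}
We omit the subscript $n$ and set
\[
E=\|w(y_{n+1}^+)\|^2,\qquad S=N\ell E,\qquad M=e^GS\ell^{-1/2},\qquad
\Theta(y)=E^{1/2}+B^{1/2}Se^{g(y)} .
\]
Here $S$ will be the size of the seed, and $M$ the size of the new pulse. By \eqref{gain} and \eqref{sizes}, we have $B\ell\approx nG=N^{o(1)}$ and
\begin{equation}\label{facts}
\begin{gathered}
M=N^{-10}X_{n+1}^2=N^{-10+o(1)},\qquad E\leq N^{-19n},\\
\Theta(y^+)\leq C(nG)^{1/2}M,\qquad BS^2e^G=(B\ell)N\ell^{1/2}ME\leq N^{-8}E .
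\end{gathered}
\end{equation}
Since $\|W-w\|_{L^1}\leq C\|w\|^2$, the third condition in \eqref{pulse} gives
\begin{equation}\label{old}
|\widehat W(y_{n+1}^+,\sigma)|\leq CN^{1/2}E,\qquad|\sigma|\leq N^2 .
\end{equation}

\smallskip
\noindent\emph{The seed.}
On $[y_{n+1}^+,y^-]$ we have $a_0=0$. As long as $\vartheta\leq N^{-5}$, the last estimate in \eqref{zL2} shows that
\begin{equation}\label{free}
w_j(y,t)=f_j(t-c_jy)+O_{L^2}(N^{-5}E^{1/2}),
\end{equation}
where $f_j$ is a translate of $w_j(y_{n+1}^+)$, supported in $[-CN^{-3},CN^{-3}]$. In particular $\|w\|\leq2E^{1/2}$, and Lemma~\ref{l:lyap} improves the bound on $\vartheta$ to $N^{-6}$. So the solution reaches $y^-$. From \eqref{Weq}, \eqref{old} and $N^{1/2}\leq N\ell$, we obtain
\begin{equation}\label{seedup}
|\widehat W(y^-,\sigma)|\leq C(N+|\sigma|)\ell E,\qquad|\sigma|\leq N^2 .
\end{equation}

At the resonant frequency we need the leading term. For $y\geq CN^{-3}$ the functions $f_k(t-c_ky)$ have disjoint supports, and $\widehat{f_k^2}(\sigma_*)=\|f_k\|^2+O(N^{-2}E)$. For such $y$, \eqref{hfree} and \eqref{free} give
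\[
\frac d{dy}\Big(e^{i\sigma_*c_jy}\widehat W_j(y,\sigma_*)\Big)
=-i\sigma_*\sum_kQ_j(e_k)\|f_k\|^2e^{i\sigma_*(c_j-c_k)y}+O(N^{-1}E).
\]
The terms with $k\neq j$ oscillate, and their integrals are $O(E)$. The range $y\leq CN^{-3}$ contributes $O(N^{-2}E)$ by \eqref{Weq}. Together with \eqref{old}, this yields
\begin{equation}\label{seed}
e^{i\sigma_*c_jy^-}\widehat W_j(y^-,\sigma_*)=-i\sigma_*y^-q_j\|f_j\|^2+o(1)S .
\end{equation}

\smallskip
\noindent\emph{The upper bound.}
We claim that on $[y^-,y^+]$
\begin{equation}\label{boot}
\vartheta(y)\leq N^{-5},\qquad\|w(y)\|\leq C_1\Theta(y),
\end{equation}
for a constant $C_1\geq4$ to be chosen. Both inequalities are strict at $y^-$. Assume that they hold up to some $y$. In this paragraph $C$ does not depend on $C_1$, and $n$ is large in terms of $C_1$. We have $|h|\leq C(N+|\sigma|)\|w\|^2$, and by \eqref{facts}
\begin{equation}\label{weighted}
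\int_{y^-}^{y^+}e^{-g}\Theta^2\,dy'\leq2d\,(E+BS^2e^G)\leq\frac{C\ell E}n .
\end{equation}

For $\sigma\in\mathcal B$, Duhamel's formula with Lemma~\ref{l:amp}(i), \eqref{seedup} and \eqref{weighted} gives
\begin{equation}\label{band}
|\widehat W(y,\sigma)|\leq Ce^{g(y)}S\,(1+C_1^2/n)\leq Ce^{g(y)}S .
\end{equation}
So the band contributes at most $C\Theta(y)$ to $\|W(y)\|$.

For $\sigma\notin\mathcal B$ with $|\sigma|\leq N^2$, the same argument gives
\[
|\widehat W(y,\sigma)|\leq CC_1^2N^2\big(e^{\theta g}E+BS^2e^{2g}\big).
\]
Here $BS^2e^{2g}\leq\Theta(y^+)\Theta(y)\leq N^{-9}\Theta(y)$. We also have $e^{\theta g}E\leq N^{-5}\Theta(y)$. Indeed, if $e^{(1-\theta)g}\geq N^5$, this follows from $E\leq B^{1/2}S$. Otherwise $e^{\theta g}\leq N^{5/(1-\theta)}$, and it follows from $E^{1/2}\leq N^{-9n}$. These frequencies therefore contribute at most $CC_1^2N^{-2}\Theta(y)$.

For $|\sigma|>N^2$ we use instead the equation $w_y+A_0w_t=(A_0-A)w_t$. By the last bound in Lemma~\ref{l:amp}(i) and by \eqref{zL2}, these frequencies contribute at most $CE^{1/2}+CC_1N^{-5}\Theta(y)$ to $\|w(y)\|$. Since $\|W-w\|\leq CN^{-5}\|w\|$, we conclude that
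\begin{equation}\label{offband}
\|\widehat W(y)\|_{L^2(\R\setminus\mathcal B)}\leq CE^{1/2}+N^{-1}\Theta(y),
\end{equation}
and that $\|w(y)\|\leq C\Theta(y)$. Taking $C_1$ larger than twice this last constant improves the second inequality in \eqref{boot}. Lemma~\ref{l:lyap} then gives
\[
\vartheta\leq CN^{-6}+CN^4\Theta(y^+)\leq N^{-6+o(1)},
\]
which improves the first. By continuity, the solution reaches $y^+$ and satisfies \eqref{boot}. In particular,
\begin{equation}\label{sup}
\sup_{[y_{n+1}^+,y^+]}\|w\|\leq C(nG)^{1/2}M,
\end{equation}
which gives the upper bound in \eqref{obukhov}.

\smallskip
\noindent\emph{The lower bound.}
Apply Duhamel's formula at $\sigma_*$. By \eqref{weighted}, the source contributes $O(e^GS/n)$. By Lemma~\ref{l:amp}(ii) and \eqref{seed},
\[
|\widehat W_1(y^+,\sigma_*)|=\tfrac12e^G|\sigma_*|y^-\big(q_1\|f_1\|^2+q_2\|f_2\|^2\big)+o(1)e^GS .
\]
We have $q_1>0$, $q_2\geq0$ and $\|f_1\|^2\geq E/3$, so the right-hand side is at least $ce^GS$. The support of $W(y^+)$ has length at most $C\ell$. By the Cauchy--Schwarz inequality,
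\begin{equation}\label{lower}
\|w(y^+)\|\geq ce^GS\ell^{-1/2}=cM .
\end{equation}
This is the lower bound in \eqref{obukhov}.

\smallskip
\noindent\emph{The new pulse.}
The first condition in \eqref{pulse} is contained in \eqref{boot}. For the second, let $\sigma\in\mathcal B$. By \eqref{facts},
\[
\int_{y^-}^{y^+}|h|\,dy\leq CN\ell\,(E+BS^2e^{2G})\leq CN^{-8}e^GS .
\]
Now $\eps^{1/2}G=N^{-1/2+o(1)}$, so Lemma~\ref{l:amp}(iii) and \eqref{band} give
\[
\big|2|\widehat W_1|^2-|\widehat W|^2\big|(y^+,\sigma)\leq N^{-1/3}e^{2G}S^2 .
\]
The integral of this over $\mathcal B$ is at most $CN^{-1/3}B\ell M^2=o(1)M^2$. By \eqref{offband}, the other frequencies also contribute $o(1)M^2$. Hence $2\|w_1\|^2-\|w\|^2=o(1)M^2$ at $y^+$, and \eqref{lower} gives the second condition.

For the third condition, let $|\sigma|\leq N_{n-1}^2$. Then $|\sigma|y^+\leq1$, while $\int_{y^-}^{y^+}|a_0'|\leq G/\gamma$. Gr\"onwall's inequality in \eqref{Weq}, together with \eqref{old} and \eqref{sup}, gives
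\[
|\widehat W(y^+,\sigma)|\leq C\big(N^{1/2}E+nG^2M^2\big)\leq CnG^2\|w(y^+)\|^2 .
\]
The same bound holds for $\hat w$, and $CnG^2\leq N_{n-1}^{1/2}$ by \eqref{sizes}.
\end{proof}

\subsection{Shooting}

By \eqref{obukhov}, an amplitude that is too large or too small moves further from $1$ at each step. As in \cite{CDP26}, we select the amplitude on the top shell by continuity.

\begin{proposition}\label{p:shoot}
Let $n_0$ be sufficiently large, let $n_1>n_0$, and let $\mu\in[G_{n_0}^{-1},G_{n_0}]$. There is a solution of \eqref{sys} on $[y_{n_1}^+,1/\overline c]$ that satisfies \eqref{cone} and
\[
X_{n_0}=\mu,\qquad G_n^{-1}\leq X_n\leq G_n\quad\text{for }n_0\leq n\leq n_1 .
\]
Moreover, $\vartheta\leq N_n^{-5}$ on $[y_{n+1}^+,y_n^+]$ for $n_0\leq n<n_1$, and $\vartheta\leq N_{n_0-1}^{-5}$ on $[y_{n_0}^+,1/\overline c]$.
\end{proposition}

\begin{proof}
Fix $\chi\in C_c^\infty(0,1)$ with $\|\chi\|=1$ and $|\hat\chi(\sigma)|\leq C|\sigma|^{20}$. For $\kappa\in I_{n_1}:=[G_{n_1}^{-1},G_{n_1}]$, take
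\[
w(y_{n_1}^+,t)=\kappa N_{n_1}^{-19/2}\chi\big(N_{n_1}(t-\underline cy_{n_1}^+)\big)e_1 .
\]
Then $X_{n_1}=\kappa$ and $\|w_{tt}\|\leq C\kappa N_{n_1}^{-8}$. For $|\sigma|\leq N_{n_1-1}^2$, we have $|\hat w(\sigma)|\leq N_{n_1}^{-25}\leq\|w\|^2$. So this is an $n_1$-pulse.

Suppose that $I_{n+1}\subset I_{n_1}$ is a closed interval of parameters for which the solution reaches $y_{n+1}^+$ as an $(n+1)$-pulse, and that $X_{n+1}$ maps $I_{n+1}$ onto $[G_{n+1}^{-1},G_{n+1}]$. By Proposition~\ref{p:transfer} and Lemma~\ref{l:lwp}, $X_n$ is defined and continuous on $I_{n+1}$. By \eqref{obukhov}, it takes a value at least $cG_{n+1}^2>G_n$, and a value at most $C(nG_n)^{1/2}G_{n+1}^{-2}<G_n^{-1}$. Hence $X_n$ maps some closed interval $I_n\subset I_{n+1}$ onto $[G_n^{-1},G_n]$. We continue down to $n_0$ and choose $\kappa\in I_{n_0}$ with $X_{n_0}=\mu$.

Beyond $y_{n_0}^+$ we have $a_0=0$. As long as $\vartheta\leq N_{n_0-1}^{-5}$, estimate \eqref{zL2} gives $\|w\|\leq2\|w(y_{n_0}^+)\|$. Lemma~\ref{l:lyap} with $N=N_{n_0-1}$ then improves the bound on $\vartheta$, so the solution extends to $1/\overline c$.
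\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\bar u(x)=U(a_0(x),0)$ with $a_0$ from \eqref{datum}, and let $T_0=\underline c/\overline c$. It suffices to treat $T=T_0$. Shorter intervals follow by restriction, and longer ones by a dilation of $(x,t)$, which does not increase H\"older norms.

\smallskip
\noindent\emph{Compactness.}
Fix $\mu$ and consider the solutions of Proposition~\ref{p:shoot} as $n_1\to\infty$. By \eqref{sys} and \eqref{zy}, the functions $w$ and $z-z_0$ and their first derivatives are bounded by $CN_n^{-4}$ on $[y_{n+1}^+,y_n^+]$, and by $CN_{n_0-1}^{-4}$ on $[y_{n_0}^+,1/\overline c]$. A subsequence therefore converges locally uniformly on $(0,1/\overline c]\times[0,T_0]$. The limit satisfies \eqref{cons}, \eqref{cone}, and the same bounds. It also has
\begin{equation}\label{nontrivial}
X_{n_0}=\mu,\qquad X_n\geq G_n^{-1}\quad\text{for all }n\geq n_0 .
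\end{equation}

Extend $w$ and $z-z_0$ by zero to $y\leq0$ and to $y\geq1/\overline c$. The extension is continuous at $y=0$ by the bounds above, and at $y=1/\overline c$ by \eqref{cone}. Thus $w$ and $z-z_0$ are Lipschitz on $\R\times[0,T_0]$, with norms at most $CN_{n_0-1}^{-4}$, and they vanish at $t=0$. The equations \eqref{noncons} hold almost everywhere.

\smallskip
\noindent\emph{Return to the original variables.}
Let
\[
\Phi(y,t)=y+\int_0^t\lambda_0\big(U(a,w)(y,s)\big)\,ds .
\]
The integrand depends only on $w$, so it is Lipschitz. By \eqref{noncons}, $\Phi_y=J$. Hence $(y,t)\mapsto(\Phi,t)$ is a $C^1$ diffeomorphism of the strip, $C^1$-close to the identity, and $\Phi(0,t)=0$. Define $u$ by
\[
u(\Phi(y,t),t)=U(a,w)(y,t).
\]
Then $u(\cdot,0)=\bar u$. Property (i) follows from \eqref{holder} when $n_0$ is large. Property (ii) holds because $a_0$ is locally Lipschitz away from $0$.

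By \eqref{noncons}, $u_t+DF(u)u_x=0$ almost everywhere. The chain rule then shows that \eqref{CL} and all entropy equalities hold in the sense of distributions in $\{x\neq0\}$. Since $u$ is continuous, the boundary terms on the two sides of $x=0$ cancel, and these identities hold on the whole strip. The same argument, with $w=0$ and $z=z_0$, shows that the stationary function $\bar u(x)$ is a solution satisfying (i)--(iii).

\smallskip
\noindent\emph{Non-uniqueness.}
The stationary solution takes its values on the curve $\{w=0\}$. By \eqref{nontrivial} and \eqref{cone}, $u$ leaves this curve at some time $t\leq\overline cy_n^+$, for every $n$. So $u$ differs from $\bar u$ at arbitrarily small times. Finally, $\Phi$ is the flow of the Lipschitz velocity field $\lambda_0(u)$. Thus $u$ determines $\Phi$, then $w(y,t)$, and then $\mu$. Different values of $\mu$ therefore give different solutions.
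\end{proof}

\section{Examples}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{cor:string}]
The flux is $F(p,v)=(-v,-\Sigma(\rho)e)$, where $\rho=|p|$ and $e=p/\rho$. Put $s_\parallel=\Sigma'(\rho)^{1/2}$ and $s_\perp=(\Sigma(\rho)/\rho)^{1/2}$, so that $0<s_\parallel<s_\perp$. The energy $\frac12|v|^2+\int^\rho\Sigma$ is an entropy with flux $-\Sigma(\rho)\,e\cdot v$. Its Hessian has the positive eigenvalues $1,1,s_\parallel^2,s_\perp^2$. The characteristic speeds and eigenvectors are
\begin{align*}
\lambda_0&=-s_\perp,& r_0&=(e^\perp,s_\perp e^\perp),&
\lambda_1&=-s_\parallel,& r_1&=(e,s_\parallel e),\\
\lambda_2&=s_\perp,& r_2&=(e^\perp,-s_\perp e^\perp),&
\lambda_3&=s_\parallel,& r_3&=(e,-s_\parallel e).
\end{align*}
The speeds depend only on $\rho$. So the fields $0$ and $2$ are linearly degenerate, and the fields $1$ and $3$ are genuinely nonlinear because $\Sigma''\neq0$. This gives (H1).

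With $\kappa=(s_\perp^2-s_\parallel^2)/\rho>0$, we compute
\begin{gather*}
D^2F(r_0,r_1)=D^2F(r_0,r_3)=(0,\kappa e^\perp)=\frac\kappa{2s_\perp}(r_0-r_2),\\
D^2F(r_0,r_2)=(0,\kappa e)=\frac\kappa{2s_\parallel}(r_1-r_3).
\end{gather*}
Therefore
\[
b_{12}b_{21}=-\frac{\kappa^2}{4s_\parallel s_\perp},\qquad
b_{23}b_{32}=\frac{\kappa^2}{4s_\parallel s_\perp},\qquad b_{13}=b_{31}=0 .
\]
Thus $\Gamma_{12}>0=\Gamma_{13}>\Gamma_{23}$, which is (H2). The coupled pairs are $\{1,2\}$ and $\{2,3\}$, and $c_1>c_3>c_2$, which gives (H3).

For a Kerr medium, $\Sigma(0)=0$, and $\Sigma'>0>\Sigma''$ on $(0,\infty)$. So $\Sigma'(\rho)<\Sigma(\rho)/\rho$ for every $\rho>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
For $u=(u_0,u_1,u_2)$ near $0$, let
\[
\eta=\tfrac12|u|^2+u_0u_1u_2+\tfrac13(u_1^3+u_2^3),\qquad\eta_j=\partial_{u_j}\eta .
\]
Define rational functions $f_1,f_2$ and the flux $F$ by
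\[
3f_1+2\eta_0f_2=\eta_1,\qquad2\eta_0f_1+f_2=\eta_2,\qquad F=(-2f_1f_2,\,f_1,\,f_2).
\]
Then $\nabla\eta\cdot dF=3f_1\,df_1+f_2\,df_2$. So $\eta$, which is strictly convex near $0$, is an entropy with flux $\frac32f_1^2+\frac12f_2^2$. Expanding at the origin,
\[
f_1=\tfrac13(u_1+u_1^2-u_0u_2)+O(|u|^3),\qquad
f_2=u_2+u_2^2+\tfrac13u_0u_1+O(|u|^3).
\]
Hence $DF(0)=\diag(0,\frac13,1)$. The matrix $DF$ has rank two near $0$, so $\lambda_0\equiv0$ and (H1) holds. At the origin $\nabla\lambda_j\cdot r_j=\partial_{u_j}^2f_j\neq0$ for $j=1,2$, and $b_{12}b_{21}=-\frac19$. This gives (H2), and (H3) is empty.
\end{proof}

\end{document}
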